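\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\mathcal{G}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Non-radiating co-rotating vortices]{Existence of non-radiating co-rotating vortices for the compressible Euler and rotating shallow water equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Co-rotating vortices in a compressible fluid are the classical example of a source of sound. We prove that their radiation can be suppressed exactly. Every nondegenerate rotating configuration of point vortices, and every nondegenerate smooth rotating vortex system, is a local low Mach number limit of smooth uniformly rotating solutions of the planar compressible Euler equations which are at rest outside a disk. The same holds for cyclonic configurations in rotating shallow water. The vortices are surrounded by a distant circular current with a degenerate critical layer, which acts as a perfect mirror.
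\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the barotropic flow equations
\begin{equation}\label{1-1}
\begin{cases}
\partial_t\rho+\dv(\rho\bu)=0&\text{in }\R^2\times\R,\\
\partial_t\bu+\bu\cdot\nabla\bu+f\bu^\perp+\ep^{-2}\rho^{-1}\nabla p(\rho)=0&\text{in }\R^2\times\R,
\end{cases}
\end{equation}
where $\rho>0$ is the density, $\bu$ is the velocity, $f\in\R$ is the Coriolis parameter and $(x_1,x_2)^\perp=(-x_2,x_1)$. The pressure $p$ is any function which is smooth near $\rho=1$ and satisfies $p'(1)>0$.

For $f=0$, \eqref{1-1} is the isentropic Euler system with Mach number $\ep$. For $p=\rho^2/2$ it is the rotating shallow water system with Froude number $\ep$. The formal limit as $\ep\to0$ is the incompressible Euler equation
\[
\partial_t\omega+\nabla^\perp N\omega\cdot\nabla\omega=0,\qquad N\omega(x):=\frac1{2\pi}\int_{\R^2}\log|x-x'|\,\omega(x')\,dx'.
\]
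For the justification of the low Mach number limit on bounded time intervals, see \cite{KM}.

The limit equation has many uniformly rotating solutions. Turkington \cite{Tur} desingularized rotating polygons of point vortices by a variational method; see also \cite{SV,Wan}. Hmidi and Mateu \cite{HM} obtained vortex pairs from the implicit function theorem. Their approach was extended to general nondegenerate configurations by Hassainia and Wheeler \cite{HW}, and to cores with two interfaces by Cao, Qin, Zhan and Zou \cite{CQZZ}. Baroncini et al.\ \cite{Bar} placed a shrinking polygon of vortices at the center of a Rankine vortex. Rotating solutions with regular vorticity near radial ones were found in \cite{CCG}. Enciso, Fern\'andez and Ruiz \cite{EFR1,EFR2} constructed stationary and rotating flows with compactly supported velocity which are not locally radial; see also \cite{EF}.

For $\ep>0$ there is an obstruction. A wave proportional to $e^{ik(\theta-\Om t)}$ propagates to infinity as soon as $|k\Om|>|f|$, so infinitely many harmonics of a rotating pattern lie in the continuous spectrum. Indeed, the co-rotating pair is the standard example in Lighthill's theory of aerodynamic sound \cite{Lig,MO,Pow}, and its radiation has been computed directly in \cite{MLM}. In shallow water the corresponding effect is the spontaneous emission of inertia--gravity waves, which is generally expected to accompany unsteady vortical motion \cite{FMN,Sug}. Subsonic translating pairs \cite{MP} and stationary flows \cite{FF} do not meet this obstruction, and neither do vortices at zero Froude number \cite{dVV}.

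It is therefore natural to ask whether a given rotating incompressible flow can be realized for all time in an unbounded compressible fluid without any radiation. We know of no such result, even for a pair of vortices. We show that the answer is yes for every nondegenerate configuration, provided that a circular current is added far away.

A solution of \eqref{1-1} is called \emph{rotating with angular velocity $\Om$} if it has the form
\begin{equation}\label{1-2}
\big(\rho(Q_{-\Om t}x),\ Q_{\Om t}\bu(Q_{-\Om t}x)\big),
\end{equation}
where $Q_\theta$ is the counterclockwise rotation by $\theta$. We identify it with its profile $(\rho,\bu)$. Throughout the paper we assume
\begin{equation}\label{1-3}
\Om\neq0,\qquad f/\Om\notin[-2,0).
\end{equation}
This includes the Euler case and every cyclonic rotation.

The first kind of limit flows that we treat have smooth vorticity. Let $\omega_0\in C_c^\infty(\R^2)$ be non-radial and put $\Psi_0=N\omega_0-\frac\Om2|x|^2$. We call $\omega_0$ a \emph{smooth rotating vortex system} if it is supported in a union $D$ of bounded smooth domains $D_1,\dots,D_n$ with disjoint closures, and
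\begin{equation}\label{1-4}
\omega_0=F_j(\Psi_0)\quad\text{in }D_j,
\end{equation}
where $F_j\in C^\infty(\R)$ vanishes on an open interval $I_j\supset\Psi_0(\partial D_j)$. Then $\omega_0(Q_{-\Om t}x)$ solves the incompressible Euler equation. With $\partial_\theta=x^\perp\cdot\nabla$, the pair $(\partial_\theta\omega_0,0)$ solves
\begin{equation}\label{1-5}
\eta=F_j'(\Psi_0)(N\eta+c_j)\ \text{ in }D_j,\qquad \int_{D_j}\eta=0,\qquad j=1,\dots,n.
\end{equation}
We say that $\omega_0$ is \emph{nondegenerate} if every solution $(\eta,c)\in C(\overline D)\times\R^n$ of \eqref{1-5} is a multiple of this one.

A direct perturbation from $\ep=0$ would have to cancel one outgoing wave for each harmonic. We avoid these infinitely many conditions by surrounding the vortices with a current which co-rotates with them on one circle. Its velocity relative to the pattern vanishes there like $d^4$, where $d$ is the distance to the circle. The linearized equation contains a potential equal to the gradient of the potential vorticity divided by this relative velocity. In an incompressible fluid the quotient would be of order $d^{-2}$, like the potentials in \cite{EFR1}. In a compressible fluid, rigid rotation creates a density gradient, so the numerator does not vanish and the potential is of order $d^{-4}$. This forces the non-radial part of the flow to vanish to infinite order on the circle, and the flow can be continued radially outside. That the potential vorticity gradient at a critical layer can counteract radiation is known in the linear theory of cyclones \cite{SM}. Here the confinement is exact and nonlinear.

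\begin{theorem}\label{thm1}
Suppose \eqref{1-3} holds, and let $\omega_0$ be a nondegenerate smooth rotating vortex system with angular velocity $\Om$. For every sufficiently small $r_0>0$ there exist $\ep_0>0$ and $\rho_\infty>0$ such that, for every $\ep\in(0,\ep_0)$, \eqref{1-1} has a $C^\infty$ rotating solution $(\rho_\ep,\bu_\ep)$ with angular velocity $\Om$ and the following properties.
\begin{itemize}
\item[(i)] It is a circular flow for $|x|\ge r_0/\ep$, and $(\rho_\ep,\bu_\ep)=(\rho_\infty,0)$ for $|x|\geq 2r_0/\ep$.
\item[(ii)] The potential vorticity $(\curl\bu_\ep+f)/\rho_\ep$ equals $f$ in $\{|x|<r_0/(4\ep)\}\setminus D$. In particular, the flow is irrotational there if $f=0$.
\item[(iii)] $|\rho_\ep-1|+\ep|\bu_\ep|\le Cr_0$ in $\R^2$, where $C$ depends only on $p$, $f$ and $\Om$.
\end{itemize}
Moreover,
\[
(\rho_\ep,\bu_\ep)\to(1,\nabla^\perp N\omega_0)\quad\text{in }C^\infty_{loc}(\R^2)\ \text{ as }\ \ep\to0^+.
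\]
\end{theorem}

\begin{remark}
The added current has small Mach number, but its velocity is of order $r_0/\ep$. The convergence is therefore only local, and there is no conflict with Lighthill's theory, which concerns vortices in a fluid otherwise at rest. The range $-2\le f/\Om<0$ is not covered, because the sign condition \eqref{2-6} fails there.
\end{remark}

\begin{remark}
Among subsonic flows a co-rotating circle cannot be avoided. Suppose that a smooth rotating solution is circular for $|x|\ge R_*$, with $R_*>0$ minimal. If the relative speed on $|x|=R_*$ were nonzero and subsonic, then near this circle the Bernoulli function would be a smooth function of the stream function $\psi$ of Section 2. Hence $\partial_\theta\psi$ would solve a linear elliptic equation with smooth coefficients. By unique continuation it would vanish near the circle, contradicting the minimality of $R_*$.
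\end{remark}

Our second result treats point vortices. Let $n\ge2$ and $\Gamma_1,\dots,\Gamma_n\ne0$. Point vortices with these circulations, placed at distinct points $z=(z_1,\dots,z_n)$, rotate rigidly with angular velocity $\Om$ exactly when $z$ is a critical point of
\[
\mathcal H(a)=\frac1{2\pi}\sum_{i<j}\Gamma_i\Gamma_j\log|a_i-a_j|-\frac\Om2\sum_j\Gamma_j|a_j|^2 .
\]
We call $z$ \emph{nondegenerate} if $\ker D^2\mathcal H(z)$ is spanned by $z^\perp=(z_1^\perp,\dots,z_n^\perp)$.

\begin{theorem}\label{thm2}
Suppose \eqref{1-3} holds, and let $z$ be a nondegenerate critical point of $\mathcal H$. For every sufficiently small $\ep>0$, \eqref{1-1} has a $C^\infty$ rotating solution $(\rho_\ep,\bu_\ep)$ with angular velocity $\Om$, which has constant density and zero velocity outside a disk. As $\ep\to0^+$, we have $|\rho_\ep-1|+\ep|\bu_\ep|\to0$ uniformly in $\R^2$, and
\[
\curl\bu_\ep\rightharpoonup\sum_{j=1}^n\Gamma_j\delta_{z_j}
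\]
when tested against continuous functions with compact support.
\end{theorem}

\begin{remark}
No symmetry and no sign condition on the $\Gamma_j$ is required. Every co-rotating pair is nondegenerate. Indeed, if $\Gamma=\Gamma_1+\Gamma_2\neq0$, $e=a_1-a_2$ and $a_*$ is the center of vorticity, then
\[
\mathcal H=\Gamma_1\Gamma_2\Big(\frac{\log|e|}{2\pi}-\frac{\Om|e|^2}{2\Gamma}\Big)-\frac{\Om\Gamma}2|a_*|^2 .
\]
For the regular $n$-gon of equal vortices, the eigenvalues of $D^2\mathcal H$ are a fixed nonzero multiple of $k(n-k)$ and $2(n-1)-k(n-k)$, $0\le k<n$; see \cite{Hav}. Thus the theorem applies to it for all $n\ne7$.
\end{remark}

The rest of the paper has three sections. In Section 2 we derive the stream function equation, construct the circular current and introduce the function spaces. Theorem \ref{thm1} is proved in Section 3. In Section 4 we desingularize point vortices into nondegenerate smooth systems and deduce Theorem \ref{thm2}. Interior $L^p$ and Schauder estimates and the maximum principle are used as in \cite{GT}.

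\section{The stream function equation and function spaces}

A reflection of the plane changes the signs of both $\Om$ and $f$, so we assume $\Om>0$ in Sections 2 and 3. Then \eqref{1-3} means that $f\ge0$ or $f<-2\Om$. In the variable $y=\ep x$, the pair $(\rho,\ep\bu)$ solves \eqref{1-1} with $\ep=1$. We work in this variable and set
\[
h(\rho)=\int_1^\rho\frac{p'(s)}s\,ds,\qquad \kappa=2\Om+f,\qquad U(y)=\tfrac12\Om(\Om+f)|y|^2 .
\]
For a rotating solution, the equations for $\rho$ and the relative velocity $\bv=\ep\bu-\Om y^\perp$ are
\begin{equation}\label{2-1}
\dv(\rho\bv)=0,\qquad(\curl\bv+\kappa)\bv^\perp+\nabla\big(\tfrac12|\bv|^2+h(\rho)-U\big)=0 .
\end{equation}

For $(P,\beta)$ near $(0,0)$, let $\rho=R(P,\beta)$ be the solution near $1$ of $P/(2\rho^2)+h(\rho)=\beta$. It is smooth, and
\[
\partial_\beta R=\rho\Lambda,\qquad\partial_PR=-\frac{\Lambda}{2\rho},\qquad\Lambda:=\frac1{p'(\rho)-P/\rho^2}>0 .
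\]
Suppose that functions $\psi,b,q$ satisfy $\nabla b=q\nabla\psi$, and put
\begin{equation}\label{2-2}
\rho=R(|\nabla\psi|^2,b+U),\qquad\bv=\rho^{-1}\nabla^\perp\psi .
\end{equation}
Then $\frac12|\bv|^2+h(\rho)-U=b$ and $\bv^\perp=-\nabla\psi/\rho$. Hence \eqref{2-1} holds provided that
\begin{equation}\label{2-3}
-\dv\Big(\frac{\nabla\psi}\rho\Big)-\kappa+\rho q=0,
\end{equation}
and $q$ is then the potential vorticity. By the chain rule, $\rho$ times the left side of \eqref{2-3} equals $M(y,J)$, where $J=(m,\beta,q,S)=(\nabla\psi,b+U,q,D^2\psi)$ and
\begin{equation}\label{2-4}
\begin{split}
M(y,J)&=-\operatorname{tr}S+q-\kappa+T(y,J),\\
T(y,J)&=-\Lambda\rho^{-2}Sm\cdot m+q(\rho^2-1+\Lambda|m|^2)+\Lambda\nabla U\cdot m-\kappa(\rho-1).
\end{split}
\end{equation}
Here $\rho$ and $\Lambda$ are evaluated at $(|m|^2,\beta)$. Note that $M$ is smooth, and affine in $S$.

We now construct the circular current. Fix $u_*\in C^\infty([0,\infty))$ such that
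\[
u_*=0\ \text{ on }[0,\tfrac12]\cup[2,\infty),\qquad0\le u_*(t)<t\ \text{ on }(0,1),\qquad u_*(t)=t-(1-t)^4\ \text{ near }t=1 .
\]
For $r=|y|$, define the azimuthal velocity $\bar u$, the relative velocity $\bar v$ and the density $\bar\rho$ by
\begin{equation}\label{2-5}
\bar u=\Om r_0\,u_*(r/r_0),\qquad\bar v=\bar u-\Om r,\qquad h(\bar\rho)'=\bar u\Big(\frac{\bar u}r+f\Big),\qquad\bar\rho(0)=1 .
\end{equation}
This is a smooth stationary circular flow, with $\bar u=O(r_0)$ and $\bar\rho=1+O(r_0^2)$. It is at rest with a constant density $\rho_\infty$ for $r\ge2r_0$. Put
\[
\D=\{|y|<r_0\},\qquad d=r_0-|y| .
\]
We fix $r_0\le\frac12$ so small that the values of $(P,\beta)$ for this flow on $\overline\D$, which are $O(r_0^2)$, lie in the domain of $R$. From now on constants may depend on $r_0$ and $\omega_0$.

We have $\bar v<0$ on $(0,r_0)$, and $\bar v=-\Om r_0^{-3}d^4$ near $r_0$. Since $\kappa+\bar v/r=\Om+f+\bar u/r$ and $0\le\bar u/r\le\Om$, assumption \eqref{1-3} gives
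\begin{equation}\label{2-6}
\bar\rho'\Big(\kappa+\frac{\bar v}r\Big)\ge0\ \text{ on }(0,r_0],\qquad\text{with strict inequality at }r_0 .
\end{equation}
On $\D$ define
\[
\bar\psi=-\int_r^{r_0}\bar\rho\,\bar v,\qquad\bar b=\tfrac12\bar v^2+h(\bar\rho)-U,\qquad\bar q=\frac1{\bar\rho}\Big(\bar v'+\frac{\bar v}r+\kappa\Big).
\]
Then $\bar b'=\bar q\,\bar\psi'$, and the corresponding $\bar J$ satisfies $M(y,\bar J)=0$. The function $\bar\psi$ is positive, strictly decreasing and comparable to $d^5$. We can thus define $B$ by $B(\bar\psi)=\bar b$, so that $B'(\bar\psi)=\bar q$.

For $r\le r_0/2$ we have $\bar\rho=1$, $\bar q=f$ and $\bar\psi=\bar\psi(0)-\frac\Om2r^2$. We extend $B$ to a smooth function on $(0,\infty)$ by
\[
B(s)=f\,(s-\bar\psi(0))\qquad\text{for }s\ge s_1:=\bar\psi(r_0/2).
\]
By \eqref{2-6}, $\bar q'(r_0)=-\kappa\bar\rho'(r_0)/\bar\rho(r_0)^2<0$. Since $B^{(k+1)}(\bar\psi)=((\bar\rho\bar v)^{-1}\partial_r)^k\bar q$, we obtain, for small $s>0$ and $k\ge1$,
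\begin{equation}\label{2-7}
B''(s)\ge C^{-1}s^{-4/5},\qquad|B'(s)|\le C,\qquad|B^{(k+1)}(s)|\le C_ks^{1/5-k}.
\end{equation}

We will allow $B$ to vary in one direction $B_*\in C_c^\infty((0,s_1))$, to be chosen in Lemma \ref{lm3-4}. Consider the left side of \eqref{2-3} with $b=(B+\tau B_*)(\psi)$ and $q=(B+\tau B_*)'(\psi)$. Its linearization at $(\psi,\tau)=(\bar\psi,0)$ has the form $(\varphi,\tau)\mapsto L\varphi+\tau g_*$. With $E\varphi:=\bar q\varphi-\bar v\,\partial_r\varphi/\bar\rho$, the variation of the density is $\bar\rho\bar\Lambda(E\varphi+\tau B_*(\bar\psi))$. Therefore, for $\zeta\in C_c^\infty(\D)$,
\begin{align}
\int_\D\zeta L\varphi&=\mathcal Q(\varphi,\zeta):=\int_\D\Big(\frac{\nabla\varphi\cdot\nabla\zeta}{\bar\rho}+\frac{\bar q'}{\bar v}\varphi\zeta+\bar\rho\bar\Lambda\,E\varphi\,E\zeta\Big),\label{2-8}\\
\int_\D\zeta g_*&=\int_\D\bar\rho\,\big(\bar\Lambda B_*(\bar\psi)E\zeta+B_*'(\bar\psi)\zeta\big).\label{2-9}
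\end{align}
Thus $g_*\in C_c^\infty(\D)$ and $L=-\dv(A\nabla)+V$. The matrix $A$ is smooth and positive definite on $\overline\D$. The potential $V$ is smooth in $\D$, and near $\partial\D$ it is positive and comparable to $d^{-4}$. The operator $L$ commutes with rotations and reflections.

We use the Banach spaces
\begin{align*}
X&=\big\{\varphi:\ \|\varphi\|_X:=\|d^{-7}\varphi\|_{L^4(\D)}+\|d^{-5}\nabla\varphi\|_{L^4(\D)}+\|d^{-3}D^2\varphi\|_{L^4(\D)}<\infty\big\},\\
Y&=\big\{g:\ \|g\|_Y:=\|d^{-3}g\|_{L^4(\D)}<\infty\big\},\\
\mathcal W&=\big\{\omega\in C^1(\R^2):\ \operatorname{supp}\omega\subset\overline D\big\}.
\end{align*}
The operator $L:X\to Y$ is bounded. The weight $d$ is comparable to $d(y)$ on the disk of radius $d(y)^2$ about $y$. The Sobolev inequality on these disks gives
\begin{equation}\label{2-10}
|\varphi|\le Cd^6\|\varphi\|_X,\qquad|\nabla\varphi|\le Cd^4\|\varphi\|_X .
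\end{equation}

Finally we insert the vortices, which have size $\ep$ in the variable $y$, at the center of $\D$. A similar geometry appears in the incompressible construction of \cite{Bar}. The unknown is
\[
\Xi=(\omega,c,\lambda,\varphi,\tau)\in\mathcal W\times\R^n\times\R\times X\times\R .
\]
Take $\chi\in C_c^\infty(\{|y|<r_0/2\})$ equal to $1$ for $|y|\le r_0/4$. Write $\omega^\ep=\ep^{-2}\omega(\cdot/\ep)$ and put
\begin{equation}\label{2-11}
\psi=\bar\psi+\ep^2Z,\qquad Z=\chi N\omega^\ep+\varphi,\qquad\Psi(x)=N\omega(x)-\tfrac\Om2|x|^2+\varphi(\ep x)-\varphi(0).
\end{equation}
Then $\psi(\ep x)-\ep^2\Psi(x)$ is constant for $|\ep x|\le r_0/4$. Let $G_j$ be the primitive of $F_j$ which vanishes on $I_j$. Let $\mathsf F=F_j(\Psi+c_j)$ and $\mathsf G=G_j(\Psi+c_j)$ in $D_j$, and $\mathsf F=\mathsf G=0$ outside $D$. Set
\begin{equation}\label{2-12}
b=B(\psi)+\ep^2\tau B_*(\psi)+\ep^2\mathsf G(y/\ep),\qquad q=B'(\psi)+\ep^2\tau B_*'(\psi)+\mathsf F(y/\ep).
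\end{equation}

We let $\Xi$ range over a bounded convex open set $\mathcal U$ on which $(\omega,c)$ is close to $(\omega_0,0)$. More precisely, we require that $N\omega-\frac\Om2|x|^2+c_j$ map $\partial D_j$ into a fixed compact subset of $I_j$. For $\ep$ small, depending on $\mathcal U$, the following then hold. The functions $\mathsf F,\mathsf G$ vanish near $\partial D$. By \eqref{2-10}, $\frac12\bar\psi\le\psi\le2\bar\psi$, and $\psi>s_1$ for $|y|\le r_0/4$. Also $|\nabla\psi-\nabla\bar\psi|+|b-\bar b|\le C\ep$. Hence \eqref{2-2} and \eqref{2-12} are well defined, and $\nabla b=q\nabla\psi$ in $\D$.

Since $\omega_0$ is not radial, \eqref{1-4} shows that $\partial_\theta\Psi_0\not\equiv0$ in $D$. Fix $w_*\in C_c^\infty(D)$ with $\int w_*\partial_\theta\Psi_0\ne0$. We shall solve $\G^\ep(\Xi)=0$, where
\begin{equation}\label{2-13}
\begin{aligned}
\G^\ep_1&=\omega-\mathsf F+\lambda w_*,&\G^\ep_2&=\Big(\int_{D_j}(\omega-\omega_0)\Big)_{j=1}^n,\\
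\G^\ep_3&=\int(\omega-\omega_0)\,\partial_\theta\omega_0,\qquad&\G^\ep_4&=\ep^{-2}\big[M(y,J)-(\mathsf F-\omega)(y/\ep)\big].
\end{aligned}
\end{equation}
At a zero of $\G^\ep$ we have $M(y,J)=\lambda w_*(y/\ep)$. The multiplier $\lambda$ accounts for rotation invariance and will turn out to vanish.

\section{Existence of co-rotating solutions: the case of smooth vortices}

The first four lemmas verify the hypotheses of the implicit function theorem at $\ep=0$. The last two show that the resulting zeros are smooth solutions in the whole plane.

Define $\G^0_1,\G^0_2,\G^0_3$ by \eqref{2-13} with $\Psi=N\omega-\frac\Om2|x|^2$. Let $g_0=L(\frac{\chi}{2\pi}\log|y|)$, computed pointwise for $y\neq0$, and put
\[
\G^0_4=\bar\rho\,\Big(L\varphi+\tau g_*+g_0\int\omega\Big).
\]

\begin{lemma}\label{lm3-1}
We have $g_0\in Y$. For small $\ep\ge0$, the map $\G^\ep:\mathcal U\to\mathcal W\times\R^n\times\R\times Y$ is of class $C^1$. As $\ep\to0$, $\G^\ep\to\G^0$ and $D\G^\ep\to D\G^0$ uniformly on $\mathcal U$.
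\end{lemma}

\begin{proof}
The statements about the first three components follow from the smoothness of $F_j$ and the bound $\|\varphi(\ep\,\cdot)-\varphi(0)\|_{C^1(\overline D)}\le C\ep\|\varphi\|_X$. For the fourth, write $J=\bar J+\ep^2K^\ep(\Xi)$. Fix a small $\nu>0$, and let $\ep<\nu$ be so small that $\ep\overline D\subset\{|y|<\nu/2\}$.

\emph{The region $\nu\le|y|<r_0$.} Here $\mathsf F,\mathsf G,\omega$ vanish at $y/\ep$, and
\[
N\omega^\ep=\frac{\log|y|}{2\pi}\int\omega+O_\nu(\ep\|\omega\|_{\mathcal W})\quad\text{in }C^2 .
\]
Let $Z^0=\frac\chi{2\pi}\log|y|\int\omega+\varphi$, and define the linear map
\[
K^0(\Xi)=\big(\nabla Z^0,\ \bar qZ^0+\tau B_*(\bar\psi),\ B''(\bar\psi)Z^0+\tau B_*'(\bar\psi),\ D^2Z^0\big).
\]
We measure its first three components in $Y\cap L^\infty$ and the last in $Y$, all restricted to the present region. By \eqref{2-7} and \eqref{2-10}, $K^0$ is bounded, and
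\[
|B'(\psi)-B'(\bar\psi)|\le C_\nu\ep^2d^2,\qquad|B''(\psi)-B''(\bar\psi)|\le C_\nu\ep^2d^{-9}d^6=C_\nu\ep^2d^{-3}.
\]
The same bounds hold on the segment from $\bar\psi$ to $\psi$. They also hold, with an additional factor $\|\Xi-\Xi'\|$, for the difference between two points of $\mathcal U$. Multiplication by $d^{-4}$ maps $X$ into $Y\cap L^\infty$. Hence $K^\ep$ is $C^1$, and $K^\ep\to K^0$ in $C^1(\mathcal U)$.

Since $M$ is smooth, affine in $S$ and zero at $\bar J$, we have
\[
\ep^{-2}M(y,\bar J+\ep^2K)=D_JM(y,\bar J)K+O(\ep^2)
\]
as $C^1$ maps into $Y$, on bounded sets of $K$. By the definition of $L$ and $g_*$, $D_JM(y,\bar J)K^0=\G_4^0$. This proves the convergence in this region.

\emph{The region $|y|\le\nu$.} The constants here do not depend on $\nu$. We have $q=f+\mathsf F(y/\ep)$ and $\Delta\psi=-2\Om+\omega(y/\ep)+\ep^2\Delta\varphi$. Thus \eqref{2-4} gives
\[
\G^\ep_4=-\Delta\varphi+\ep^{-2}T(y,\bar J+\ep^2K^\ep),\qquad T(y,\bar J)=0,
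\]
with
\[
K^\ep=\big(\nabla Z,\ fZ+\mathsf G(y/\ep),\ \ep^{-2}\mathsf F(y/\ep),\ D^2Z\big).
\]
For fixed $\ep$ this is a $C^1$ map of $\Xi$ into $L^4$. Put $s=\ep+|y|$. Standard bounds for the logarithmic potential give
\[
|N\omega^\ep|\le C|\log s|\,\|\omega\|_{\mathcal W},\qquad|\nabla^kN\omega^\ep|\le Cs^{-k}\|\omega\|_{\mathcal W}\quad(k=1,2).
\]
Also $s\le C\ep$ on $\ep D$. So the four components of $K^\ep$ are bounded respectively by
\begin{equation}\label{3-1}
Cs^{-1},\qquad C|\log s|,\qquad Cs^{-2},\qquad Cs^{-2}+|D^2\varphi| .
\end{equation}
The same is true of $DK^\ep(\Xi)\dot\Xi$ for $\|\dot\Xi\|\le1$, with $\dot\varphi$ in place of $\varphi$. On the segment from $\bar J$ to $J$ we therefore have
\[
|m|\le Cs,\qquad|\beta|\le Cs^2|\log s|,\qquad|q|\le C,\qquad|S|\le C+\ep^2|D^2\varphi| .
\]
Using $R(0,0)=1$ and $|\nabla U|\le Cs$ in \eqref{2-4}, we find on this segment
\begin{equation}\label{3-2}
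s^{-1}|\partial_mT|+|\partial_\beta T|\le C(1+\ep^2|D^2\varphi|),\qquad|\partial_qT|\le Cs^2|\log s|,\qquad|\partial_ST|\le Cs^2 .
\end{equation}
Multiplying \eqref{3-1} by \eqref{3-2} and using $\ep^2|\log s|\le s$, we obtain
\[
|\G_4^\ep+\Delta\varphi|+|D\G^\ep_4\,\dot\Xi+\Delta\dot\varphi|\le C|\log s|+Cs\,(|D^2\varphi|+|D^2\dot\varphi|).
\]
The same bound holds for $\ep=0$, because $\G^0_4+\Delta\varphi=D_JT(y,\bar J)K^0$ for $0<|y|\le\nu$. In particular $g_0\in Y$. The right side has norm at most $C\nu^{1/2}|\log\nu|$ in $L^4(\{|y|\le\nu\})$.

Combining the two regions gives $\limsup_{\ep\to0}\|\G^\ep_4-\G^0_4\|_{C^1(\mathcal U;Y)}\le C\nu^{1/2}|\log\nu|$. It remains to let $\nu\to0$.
\end{proof}

We next study $L$. Let $H=\{\varphi\in H^1(\D):d^{-2}\varphi\in L^2(\D)\}$, and let $\mathcal K$ be the kernel of $L$ in $H$. Note that $X\subset H$.

\begin{lemma}\label{lm3-2}
We have $\mathcal K\subset X$. For $g\in Y$, the equation $L\varphi=g$ has a solution in $X$ if and only if $g$ is orthogonal to $\mathcal K$ in $L^2(\D)$.
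\end{lemma}

\begin{proof}
The space $C_c^\infty(\D)$ is dense in $H$, and $H$ embeds compactly in $L^2$. The symmetric form $\mathcal Q$ is bounded on $H$, and it becomes coercive after adding a multiple of the $L^2$ product. By the Fredholm alternative, $L\varphi=g$ is solvable in $H$ exactly when $g\perp\mathcal K$. It remains to show that $\varphi\in H$ and $L\varphi=g\in Y$ imply $\varphi\in X$.

For $k,\nu>0$ let $\varphi_k=\min(|\varphi|,k)$ and $\eta=(d+\nu)^{-6}$. We test the equation with $\zeta=\eta^4\varphi_k^2\varphi\in H$. Since $|\nabla\eta|\le6\eta/d$,
\[
A\nabla\varphi\cdot\nabla\zeta\ge\eta^4\varphi_k^2A\nabla\varphi\cdot\nabla\varphi+4\eta^3\varphi_k^2\varphi\,A\nabla\varphi\cdot\nabla\eta\ge-Cd^{-2}\eta^4\varphi_k^2\varphi^2 .
\]
Near $\partial\D$ we have $V-Cd^{-2}\ge C^{-1}d^{-4}$. Moreover $\varphi_k^2|\varphi|\le(\varphi_k^2\varphi^2)^{3/4}$ and $d^3\eta\le d^{-3}$. By H\"older's inequality, the finite quantity $I=\int d^{-4}\eta^4\varphi_k^2\varphi^2$ satisfies
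\[
I\le C\|g\|_Y\,I^{3/4}+C\|\varphi\|_{L^4}^4,
\]
with $C$ independent of $k$ and $\nu$. Letting $k\to\infty$ and $\nu\to0$ gives $d^{-7}\varphi\in L^4$.

Let $\B_1$ and $\B_2$ be the disks about $y$ of radii $\frac12d(y)^2$ and $d(y)^2$. Since $d^4V$ is bounded, the scaled interior estimate reads
\[
\|d^2\nabla\varphi\|_{L^4(\B_1)}+\|d^4D^2\varphi\|_{L^4(\B_1)}\le C\big(\|\varphi\|_{L^4(\B_2)}+\|d^4g\|_{L^4(\B_2)}\big).
\]
We multiply by $d(y)^{-7}$ and sum the fourth powers over a covering with bounded overlap. This gives $\varphi\in X$.
\end{proof}

The sign condition \eqref{2-6} rules out all non-radial neutral modes, including the first Fourier mode.

\begin{lemma}\label{lm3-3}
Every element of $\mathcal K$ is radial, and $\dim\mathcal K\le1$.
\end{lemma}

\begin{proof}
The elements of $\mathcal K$ are smooth in $\D$, and their Fourier components in $\theta$ belong to $\mathcal K$. Let $\phi(r)\cos k\theta$ or $\phi(r)\sin k\theta$ be such a component, with $k\ge1$. The last term in \eqref{2-8} is nonnegative when $\zeta=\varphi$, so
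\begin{equation}\label{3-3}
0\ge\int_0^{r_0}\Big[\frac1{\bar\rho}\Big(\phi'^2+\frac{k^2}{r^2}\phi^2\Big)+\frac{\bar q'}{\bar v}\phi^2\Big]r\,dr .
\end{equation}
Write $\phi=\bar v\xi$. Then $\phi'^2=\bar v^2\xi'^2+\bar v'(\bar v\xi^2)'$, and we integrate the last term by parts. The boundary term $r\bar v'\phi^2/(\bar\rho\bar v)$ tends to zero at $r=0$ because $\phi(0)=0$, and at $r=r_0$ by \eqref{2-10}. The definition of $\bar q$ gives
\[
\bar q'-\frac1r\Big(\frac{r\bar v'}{\bar\rho}\Big)'=-\frac{\bar v}{\bar\rho r^2}-\frac{\bar\rho'}{\bar\rho^2}\Big(\kappa+\frac{\bar v}r\Big).
\]
Hence \eqref{3-3} becomes
\begin{equation}\label{3-4}
0\ge\int_0^{r_0}\Big[\bar v^2\xi'^2+\frac{k^2-1}{r^2}\bar v^2\xi^2+|\bar v|\frac{\bar\rho'}{\bar\rho}\Big(\kappa+\frac{\bar v}r\Big)\xi^2\Big]\frac{r\,dr}{\bar\rho}.
\end{equation}
All three terms are nonnegative by \eqref{2-6}. The first forces $\xi$ to be constant, and the third forces it to vanish near $r_0$. Thus $\phi=0$.

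A radial element of $\mathcal K$ solves a linear second order ordinary differential equation and is regular at the origin. It is therefore determined by its value at $0$.
\end{proof}

If $\mathcal K=\{0\}$, let $X_*=X\times\{0\}$. If $\mathcal K$ is spanned by $\varphi_*\ne0$, let
\[
X_*=\Big\{(\varphi,\tau)\in X\times\R:\int_\D\varphi\varphi_*=0\Big\}.
\]
From now on $(\varphi,\tau)$ is restricted to $X_*$.

\begin{lemma}\label{lm3-4}
The function $B_*$ can be chosen so that $\G^0$ has a zero $\Xi_0=(\omega_0,0,0,\varphi_0,\tau_0)$ at which
\[
D\G^0(\Xi_0):\mathcal W\times\R^n\times\R\times X_*\to\mathcal W\times\R^n\times\R\times Y
\]
is an isomorphism.
\end{lemma}

\begin{proof}
We first arrange that $(\varphi,\tau)\mapsto L\varphi+\tau g_*$ is an isomorphism from $X_*$ to $Y$. If $\mathcal K=\{0\}$, we take $B_*=0$. Otherwise, by Lemma \ref{lm3-2}, we need $\int g_*\varphi_*\ne0$.

Suppose that this integral vanishes for every $B_*$. The function $\gamma=B_*(\bar\psi)$ is an arbitrary element of $C_c^\infty((r_0/2,r_0))$, and \eqref{2-9} gives
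\[
\int\Big(\bar\rho\bar\Lambda\gamma\,E\varphi_*+\frac{\gamma'\varphi_*}{\bar v}\Big)r\,dr=0 .
\]
So $\xi=r\varphi_*/\bar v$ satisfies $\xi'=r\bar\rho\bar\Lambda E\varphi_*$, that is,
\[
(1+\bar\Lambda\bar v^2)\,\xi'=\bar\Lambda\bar v\Big(\kappa+\frac{2\bar v}r\Big)\xi\qquad\text{on }(r_0/2,r_0).
\]
The coefficients are smooth up to $r_0$, and $\xi=O(d^2)$ by \eqref{2-10}. Hence $\xi=0$ on this interval. By uniqueness for the radial equation $L\varphi_*=0$, we get $\varphi_*\equiv0$, a contradiction.

We can now define $(\varphi_0,\tau_0)\in X_*$ by $L\varphi_0+\tau_0g_*=-g_0\int\omega_0$. Then $\G^0(\Xi_0)=0$.

The first three components of $\G^0$ do not depend on $(\varphi,\tau)$, so $D\G^0(\Xi_0)$ is block triangular. It remains to consider the map
\[
(\eta,c,\lambda)\mapsto\Big(\eta-\sum_j\mathbf 1_{D_j}F_j'(\Psi_0)(N\eta+c_j)+\lambda w_*,\ \Big(\int_{D_j}\eta\Big)_j,\ \int\eta\,\partial_\theta\omega_0\Big).
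\]
It is a compact perturbation of the identity on $\mathcal W\times\R^{n+1}$, so it suffices to prove that it is injective. Take an element of its kernel, multiply the first equation by $\partial_\theta\Psi_0=N\partial_\theta\omega_0$ and integrate. We have $F_j'(\Psi_0)\partial_\theta\Psi_0=\partial_\theta\omega_0$ and $\int_{D_j}\partial_\theta\omega_0=0$, and $N$ is symmetric. What remains is $\lambda\int w_*\partial_\theta\Psi_0=0$, so $\lambda=0$. By nondegeneracy $(\eta,c)$ is a multiple of $(\partial_\theta\omega_0,0)$, and the last equation shows that it is zero.
\end{proof}

Choose $\mathcal U$ containing $\Xi_0$. The next lemma removes the multiplier.

\begin{lemma}\label{lm3-5}
If $\G^\ep(\Xi)=0$, with $\ep>0$ and $\|\Xi-\Xi_0\|$ sufficiently small, then $\lambda=0$. Thus \eqref{2-3} holds in $\D$.
\end{lemma}

\begin{proof}
Let $e$ be a primitive of $h$, and consider
\[
\ell=\frac{|\nabla\psi|^2}{2\rho}+\rho\,(b+U)-e(\rho)-\kappa\psi\in W^{1,4}(\D).
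\]
The partial derivative of this expression with respect to $\rho$ vanishes by \eqref{2-2}. Since $U$ is radial and $\partial_\theta b=q\,\partial_\theta\psi$,
\[
0=\int_\D\partial_\theta\ell=\int_\D\Big(\frac{\nabla\psi\cdot\nabla\partial_\theta\psi}\rho+(\rho q-\kappa)\,\partial_\theta\psi\Big)=\int_\D\frac{M(y,J)}\rho\,\partial_\theta\psi .
\]
There is no boundary term, because $\nabla\psi=0$ on $\partial\D$. Inserting $M=\lambda w_*(y/\ep)$ gives
\[
\lambda\int_D\frac{w_*(x)\,\partial_\theta\Psi(x)}{\rho(\ep x)}\,dx=0 .
\]
The integral is close to $\int w_*\partial_\theta\Psi_0\ne0$.
\end{proof}

We now show that the circle $\partial\D$ confines the perturbation completely.

\begin{lemma}\label{lm3-6}
In the situation of Lemma \ref{lm3-5}, $\rho$ and $\bv$ are smooth in $\D$. All derivatives of $\rho-\bar\rho$ and of $\bv-\bar v\,y^\perp/|y|$ vanish to infinite order on $\partial\D$.
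\end{lemma}

\begin{proof}
Locally in $\D$, $b$ and $q$ are smooth functions of $\psi$. So $M(y,J)=0$ is a quasilinear elliptic equation with smooth coefficients, whose principal matrix is $\mathbf a=\mathrm{Id}+\Lambda\rho^{-2}\nabla\psi\otimes\nabla\psi$. Since $\psi\in W^{2,4}\subset C^{1,1/2}$, Schauder theory gives $\psi\in C^\infty(\D)$.

Near $\partial\D$ we have $\psi=\bar\psi+\ep^2\varphi$, $b=B(\psi)$ and $q=B'(\psi)$. We subtract $M(y,\bar J)=0$, changing first $S$ and then $(m,\beta,q)$. Since $\partial_qM=\rho^2+\Lambda|m|^2$ is bounded below, \eqref{2-7} yields an equation
\[
-\mathbf a:D^2\varphi+\mathbf e\cdot\nabla\varphi+V_1\varphi=0,\qquad|\mathbf a|+|\mathbf e|\le C,\qquad V_1\ge C^{-1}d^{-4}.
\]
For each $k$, the function $d^k$ is a supersolution in a collar $\{d<d_k\}$, because the derivative terms are only $O(d^{k-2})$. As $\varphi=0$ on $\partial\D$, the maximum principle gives
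\begin{equation}\label{3-5}
|\varphi|\le C_kd^k\qquad\text{for every }k .
\end{equation}

To estimate the derivatives, take $y_0$ with $d_0=d(y_0)$ small, and set
\[
\tilde\varphi(z)=d_0^{-5}\ep^2\varphi(y_0+d_0^2z),\qquad|z|<1 .
\]
Then $\|\tilde\varphi\|_{W^{2,4}}\le Cd_0$, and
\[
J-\bar J=\big(d_0^3\nabla\tilde\varphi,\ B(\bar\psi+d_0^5\tilde\varphi)-B(\bar\psi),\ B'(\bar\psi+d_0^5\tilde\varphi)-B'(\bar\psi),\ d_0D^2\tilde\varphi\big).
\]
As a function of $z$, $d_0^{-5}\bar\psi$ is bounded below and has bounded derivatives of all orders, uniformly in $y_0$. By \eqref{2-7}, the first three components of $d_0^{-1}(J-\bar J)$ are therefore functions of $(z,\tilde\varphi,\nabla\tilde\varphi)$ with uniformly bounded derivatives of all orders.

Dividing $M(y,J)-M(y,\bar J)=0$ by $d_0$, we thus obtain a uniformly elliptic equation
\[
\tilde{\mathbf a}(z,\tilde\varphi,\nabla\tilde\varphi):D^2\tilde\varphi=\tilde g(z,\tilde\varphi,\nabla\tilde\varphi),
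\]
whose coefficients are bounded in every $C^k$ independently of $y_0$. By Schauder estimates, $\tilde\varphi$ is bounded in every $C^k(\{|z|\le\frac12\})$, independently of $y_0$. Interpolation with \eqref{3-5} shows that every derivative of $\varphi$ is $O(d^k)$ for all $k$. Each $B^{(j)}(\psi)$ grows at most like a power of $1/d$, so the conclusion follows from \eqref{2-2}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm1}:}
By Lemmas \ref{lm3-1} and \ref{lm3-4}, for small $\ep$ the map $\Xi\mapsto\Xi-D\G^0(\Xi_0)^{-1}\G^\ep(\Xi)$ is a contraction of a small closed ball about $\Xi_0$. Its fixed point $\Xi_\ep$ is a zero of $\G^\ep$, and $\|\Xi_\ep-\Xi_0\|\le C\|\G^\ep(\Xi_0)\|\to0$.

By Lemma \ref{lm3-5}, the corresponding $(\rho,\bv)$ solves \eqref{2-1} in $\D$. We extend it outside $\D$ by the circular flow \eqref{2-5}. By Lemma \ref{lm3-6}, the extension is a $C^\infty$ solution of \eqref{2-1} in $\R^2$. Hence
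\[
\rho_\ep(x)=\rho(\ep x),\qquad\bu_\ep(x)=\Om x^\perp+\ep^{-1}\bv(\ep x)
\]
is the profile of a rotating solution of \eqref{1-1}.

Property (i) holds by construction. Property (ii) follows from \eqref{2-12}, because $\psi>s_1$ for $|y|\le r_0/4$. Since $(\rho,\bv)$ converges uniformly to the circular flow as $\ep\to0$, (iii) holds after decreasing $\ep_0$.

On a fixed disk in the variable $x$ we have $\bu_\ep=\Om x^\perp+\nabla^\perp\Psi/\rho_\ep$. By \eqref{2-11}, $\Psi$ is bounded in $W^{2,4}$ there and tends to $\Psi_0$ in $C^1$. It solves $M=0$ with
\[
m=\ep\nabla\Psi,\qquad\beta=\ep^2(f\Psi+\mathsf G+U(x))+\beta_\ep,\qquad q=f+\mathsf F,\qquad S=D^2\Psi,
\]
where $\beta_\ep=O(\ep^2|\log\ep|)$ is a constant. The coefficients of this elliptic equation are smooth functions of $(x,\Psi,\nabla\Psi)$, with bounds independent of $\ep$. Interior Schauder estimates give $\Psi\to\Psi_0$ and $\rho_\ep\to1$ in $C^\infty_{loc}$. Therefore $\bu_\ep\to\nabla^\perp N\omega_0$ in $C^\infty_{loc}$.\qed

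\section{Existence of co-rotating solutions: the case of point vortices}

To apply Theorem \ref{thm1} we need a smooth desingularization which is nondegenerate in the sense of \eqref{1-5}. As in \cite{HM,HW}, we rescale the cores and separate the first Fourier mode from the others. For cores with two interfaces it was observed in \cite{CQZZ} that only one weighted combination of the first modes has to be balanced. For smooth cores this combination is the force $\mathcal P_j$ in \eqref{4-3}. In this section $y$ denotes the rescaled variable in a core.

We start with a single radial core.

\begin{lemma}\label{lm4-1}
There exist a nondecreasing $g\in C^\infty(\R)$ vanishing exactly on $(-\infty,0]$, a radial $w_0\in C_c^\infty(\R^2)$ with $\int w_0=1$, and $c_0\in\R$, such that $w_0=g(W)$ with $W=c_0-Nw_0$, and the following holds. If $\B$ is an open disk centered at $0$ which contains $\operatorname{supp}w_0$, then
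\[
(w,c,\mu)\mapsto\Big(w-g'(W)(c-Nw-\mu\cdot y),\ \int w,\ \int y\,w\Big)
\]
is an isomorphism of $C(\overline\B)\times\R\times\R^2$.
\end{lemma}

\begin{proof}
Take any smooth nondecreasing $g$ vanishing exactly on $(-\infty,0]$, and let $G(s)=\int_0^sg$. For $\alpha>0$, let $W_\alpha$ be the radial solution of $\Delta W_\alpha+g(W_\alpha)=0$ with $W_\alpha(0)=\alpha$. The function $rW_\alpha'$ is negative and nonincreasing, so $W_\alpha$ becomes negative at a finite radius. Beyond it, $-2\pi rW'_\alpha$ equals the mass $\mathfrak m(\alpha)=\int g(W_\alpha)$, which is thus smooth in $\alpha$.

Multiplying $(rW_\alpha')'=-rg(W_\alpha)$ by $rW_\alpha'$ and integrating gives
\[
\mathfrak m(\alpha)^2=8\pi\int_{\R^2}G(W_\alpha)\le8\pi\alpha\,\mathfrak m(\alpha).
\]
So $0<\mathfrak m(\alpha)\le8\pi\alpha$, and $\mathfrak m$ is not constant. Fix $\alpha$ with $\mathfrak m'(\alpha)\ne0$. After replacing $g(s)$ by $g(\mathfrak m s)/\mathfrak m$ and $\alpha$ by $\alpha/\mathfrak m$, where $\mathfrak m=\mathfrak m(\alpha)$, we may also assume that $\mathfrak m(\alpha)=1$. Put $W=W_\alpha$ and $w_0=g(W)$. Then $W+Nw_0$ is radial and harmonic, hence equal to a constant $c_0$.

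The map in the statement is a compact perturbation of the identity. Let $(w,c,\mu)$ be in its kernel, and put $\zeta=Nw+\mu\cdot y-c$. Then $\Delta\zeta=w=-g'(W)\zeta$ in $\R^2$, and
\[
\int w\nabla W=-\int\zeta\nabla w_0=\mu+\int w_0\nabla Nw=\mu-\int w\nabla Nw_0=\mu+\int w\nabla W .
\]
So $\mu=0$. Consequently each Fourier coefficient $\zeta_k(r)$ with $k\ge1$ is $O(r)$ at zero and a multiple of $r^{-k}$ for large $r$.

The function $v=-W'>0$ solves $v''+v'/r-v/r^2+g'(W)v=0$. The substitution $\zeta_k=v\xi$ gives, as in \eqref{3-4},
\[
\int_0^\infty v^2\Big(\xi'^2+\frac{k^2-1}{r^2}\xi^2\Big)r\,dr=0 .
\]
The radial part of $\zeta$ is a multiple of $\partial_\alpha W_\alpha$. Hence $\zeta=t\,\partial_\alpha W_\alpha+e\cdot\nabla W$ for some $t\in\R$ and $e\in\R^2$. Now $\int w=-t\,\mathfrak m'(\alpha)$ and $\int y\,w=e$. Therefore $\zeta=0$, $w=0$ and $c=0$.
\end{proof}

Let $\sigma$ denote the core size, and let $a$ be close to $z$. For $w_1,\dots,w_n\in C(\overline\B)$ put
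\[
\Phi_j(x)=\sum_{i\ne j}\frac{\Gamma_i}{2\pi}\int_\B\log|x-a_i-\sigma y|\,w_i(y)\,dy-\frac\Om2|x|^2 .
\]
We consider, for $j=1,\dots,n$, the system
\begin{equation}\label{4-1}
w_j=g\Big(c_j-Nw_j-\mu_j\cdot y-\frac{\Phi_j(a_j+\sigma y)-\Phi_j(a_j)}{\Gamma_j}\Big),\qquad\int w_j=1,\qquad\int y\,w_j=0 .
\end{equation}
It is smooth in all its variables near $(a,\sigma)=(z,0)$, and for $\sigma=0$ it is solved by $(w_j,c_j,\mu_j)=(w_0,c_0,0)$. By Lemma \ref{lm4-1} and the implicit function theorem, it has a solution $(w,c,\mu)$ which depends smoothly on $(a,\sigma)$. The linearization in $(w,c,\mu)$ at this solution is invertible. The argument of $g$ is negative near $\partial\B$, so elliptic regularity gives $w_j\in C_c^\infty(\B)$.

For $\sigma>0$ set
\[
\omega=\sum_j\frac{\Gamma_j}{\sigma^2}\,w_j\Big(\frac{x-a_j}\sigma\Big),\qquad\Psi=N\omega-\frac\Om2|x|^2,\qquad D_j=a_j+\sigma\B .
\]
With $C_j=c_j+\Phi_j(a_j)/\Gamma_j+\frac1{2\pi}\log\sigma$, the first equation in \eqref{4-1} becomes
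\begin{equation}\label{4-2}
w_j(y)=g\big(C_j-\Gamma_j^{-1}\Psi(a_j+\sigma y)-\mu_j\cdot y\big).
\end{equation}
We adjust the centers so that the multipliers $\mu_j$ vanish.

\begin{lemma}\label{lm4-2}
For small $\sigma>0$ there exists $a_\sigma$, with $a_\sigma\to z$ as $\sigma\to0$, such that $\mu(a_\sigma,\sigma)=0$ and $\dim\ker D_a\mu(a_\sigma,\sigma)\le1$.
\end{lemma}

\begin{proof}
By \eqref{4-2}, $w_j\,\big(\sigma\Gamma_j^{-1}(\nabla\Psi)(a_j+\sigma y)+\mu_j\big)$ is the gradient of a function with compact support in $\B$. It is therefore orthogonal to every divergence-free field. Taking constant fields and using $\int w_j\nabla Nw_j=0$, we get
\begin{equation}\label{4-3}
\mu_j=-\frac\sigma{\Gamma_j^2}\,\mathcal P_j,\qquad\mathcal P_j(a,\sigma):=\Gamma_j\int w_j(y)\,(\nabla\Phi_j)(a_j+\sigma y)\,dy .
\end{equation}
Taking the field $(a_j+\sigma y)^\perp$ and using $\int y\,w_j=0$, we get $\int_{D_j}\omega\,\partial_\theta\Psi=a_j^\perp\cdot\mathcal P_j$. Since $\int\omega\,\partial_\theta N\omega=0$, it follows that
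\begin{equation}\label{4-4}
a^\perp\cdot\mathcal P(a,\sigma)=0 .
\end{equation}

The map $\mathcal P$ is smooth near $(z,0)$, and $\mathcal P(a,0)=\nabla\mathcal H(a)$. The matrix $D^2\mathcal H(z)$ is invertible on the orthogonal complement of $z^\perp$. The implicit function theorem thus gives $a_\sigma\to z$ such that $\mathcal P(a_\sigma,\sigma)$ is a multiple of $z^\perp$. As $a_\sigma^\perp\cdot z^\perp\ne0$, \eqref{4-4} shows that this multiple is zero. The rank of $D_a\mathcal P$ is at least $2n-1$ near $(z,0)$, and \eqref{4-3} completes the proof.
\end{proof}

Let $\omega_\sigma$ be the vorticity which corresponds to $a=a_\sigma$.

\begin{lemma}\label{lm4-3}
For small $\sigma>0$, $\omega_\sigma$ is a nondegenerate smooth rotating vortex system with angular velocity $\Om$.
\end{lemma}

\begin{proof}
By \eqref{4-2}, condition \eqref{1-4} holds with
\[
F_j(s)=\Gamma_j\sigma^{-2}g(C_j-s/\Gamma_j),\qquad I_j=\{s:C_j-s/\Gamma_j<0\}.
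\]
Since some $z_j\ne0$, $\omega_\sigma$ is not radial.

Let $(\eta,\hat c)$ solve \eqref{1-5}. Define $\dot a_j=\Gamma_j^{-1}\int_{D_j}x\,\eta$, and define $\dot w_j$ by
\[
\eta(a_j+\sigma y)=\Gamma_j\sigma^{-2}\big(\dot w_j-\sigma^{-1}\dot a_j\cdot\nabla w_j\big)(y).
\]
Thus $\eta$ is the variation of $\omega$ produced by $(\dot w,\dot a)$, and $\int\dot w_j=0$, $\int y\,\dot w_j=0$. Write $g'$ for the derivative of $g$ at the argument in \eqref{4-2}. Then $\nabla w_j=-\sigma\Gamma_j^{-1}g'\,(\nabla\Psi)(a_j+\sigma y)$, so \eqref{1-5} reads
\[
\dot w_j=-\Gamma_j^{-1}g'\,\big(\hat c_j+(N\eta+\dot a_j\cdot\nabla\Psi)(a_j+\sigma y)\big).
\]
This is the linearization of \eqref{4-2} with $\dot C_j=-\hat c_j/\Gamma_j$ and $\dot\mu_j=0$. Hence, for a suitable $\dot c$, the vector $(\dot w,\dot c,\dot\mu,\dot a)$ with $\dot\mu=0$ solves the linearization of \eqref{4-1}. By invertibility in $(w,c,\mu)$,
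\[
\dot w=D_aw\,\dot a,\qquad0=D_a\mu\,\dot a .
\]

If $\dot a=0$, then $\dot w=0$ and $\eta=0$. In that case also $\hat c=0$, because $F_j'(\Psi)\not\equiv0$ in $D_j$. So $(\eta,\hat c)\mapsto\dot a$ is an injective linear map into $\ker D_a\mu$. By Lemma \ref{lm4-2}, the solutions of \eqref{1-5} form a space of dimension at most one. This space contains $(\partial_\theta\omega_\sigma,0)\ne0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm2}:}
By construction, $\omega_\sigma\rightharpoonup\sum_j\Gamma_j\delta_{z_j}$ as $\sigma\to0$. For each large integer $k$, apply Theorem \ref{thm1} to $\omega_{1/k}$ with $r_0=1/k$. This is allowed, because the smallness of $r_0$ required in Section 2 depends only on $p$, $f$ and $\Om$. Choose $\ep_k$ decreasing strictly to $0$ such that, for $\ep\le\ep_k$, the corresponding solution exists and
\[
\sup_{|x|\le k}|\curl\bu_\ep-\omega_{1/k}|\le\frac1k .
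\]
We use this solution for $\ep\in(\ep_{k+1},\ep_k]$. The last inequality gives the convergence of the vorticity. The remaining assertions follow from (i) and (iii) of Theorem \ref{thm1}.\qed

\end{document}
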